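\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{exam}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\ext}{\operatorname{ext}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pp}[1]{\medskip\noindent{\bf #1}\ }

\begin{document}
\title{\bf MINIMAL POSITIVE SOLUTIONS AND LIMITING LAWS FOR PLANAR DIFFUSIONS IN A STATIONARY RANDOM MEDIUM}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract.} Let $L=\frac12\sum a_{ij}\partial_{ij}+b\cdot\nabla-V$ have stationary ergodic coefficients on $\R^2$, and let $\Gamma$ be the convex set dual to its quenched Lyapunov exponent. We identify the minimal Martin boundary of $L$. Almost surely, every minimal positive solution of $Lu=0$ has the form $u(x)=\exp\{h\cdot x+o(|x|)\}$, where $h$ is an extreme point of $\Gamma$, and every extreme point is obtained once or twice. Unless $\Gamma$ is a point, a given extreme point is almost surely obtained once. No independence, mixing or curvature is assumed. The proof rests on the identity
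$$\E\big[\mathrm{area}\{\nabla\log u(0):\ u>0,\ Lu=0\}\big]=\mathrm{area}(\Gamma).$$
As an application, consider planar Brownian motion in an isotropic Poissonian potential, conditioned to reach a distant point before it is killed. We prove that its law converges to that of a Doob transform, simultaneously in all directions outside a random countable set.

\medskip\noindent{\bf Key words and phrases:} Martin boundary, random potential, Lyapunov exponent, Doob transform, Busemann function, null Lagrangian.

\smallskip\noindent{\bf AMS subject classifications:} 60J50, 60K37, 60J60, 31C35, 35J10.

\section{Foreword and perspectives}

For a periodic elliptic operator, the minimal positive solutions are exponentials multiplied by periodic functions, and they are indexed by the boundary of a convex set. This paper establishes the counterpart of that description for stationary ergodic media in the plane. We do not decide whether doubly covered extreme points actually occur for the Poissonian potential, and we say nothing about dimensions $d\ge3$.

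\section{Introduction}

\pp{2.1} Let $(\Omega,\PP)$ be a standard probability space with a measurable, measure preserving, ergodic action $(\tau_x)_{x\in\R^2}$. We consider
$$Lu=\frac12\sum_{i,j}a_{ij}\,\partial_{ij}u+b\cdot\nabla u-Vu ,$$
where $a(x,\omega)=a(0,\tau_x\omega)$, and likewise for $b$ and $V$. We write $D(x,r)$ for an open disc, $D_r=D(0,r)$ and $D=D_1$. The following hypotheses are in force throughout.
\begin{itemize}
\item[(H1)] The matrix $a$ is symmetric and $C^2$ in $x$, with $\kappa^{-1}I\le a\le\kappa I$ and $|\nabla a|\le\kappa$ for a constant $\kappa$.
\item[(H2)] The fields $b,V$ are locally bounded, and $\Lambda_0:=1+\|b\|_{L^\infty(D)}+\|V\|_{L^\infty(D)}^{1/2}$ belongs to $L^q(\PP)$ for some $q>2$.
\item[(H3)] Almost surely, $Lu=0$ has a positive solution on $\R^2$. (This is automatic if $V\ge0$.)
\end{itemize}
Solutions are taken in $\bigcap_{p<\infty}W^{2,p}_{\rm loc}$, so they are $C^1$. Let $K$ be the convex set of positive solutions on $\R^2$ with $u(0)=1$, and $M$ its set of extreme points. These are the \emph{minimal} solutions: a solution $v$ with $0\le v\le u\in M$ is a multiple of $u$. The set $M$ is the minimal Martin boundary. We say that $u>0$ \emph{has slope} $h$ if $\log u(x)=h\cdot x+o(|x|)$ as $|x|\to\infty$.

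Set
\begin{equation}\label{defF}
F(x,y)=\max_{u\in K}\log\frac{u(y)}{u(x)},\qquad \alpha(\xi)=\lim_{t\to\infty}\frac{\E F(0,t\xi)}t .
\end{equation}
The function $\xi\mapsto\E F(0,\xi)$ is subadditive, and it is Lipschitz by (\ref{grad}) below. So the limit exists and is the support function of the non-empty compact convex set
$$\Gamma=\{h\in\R^2:\ h\cdot\xi\le\alpha(\xi)\text{ for all }\xi\}.$$
For Brownian motion in a potential $V\ge0$, $\alpha$ is the usual quenched Lyapunov exponent (Theorem \ref{thB}).

\pp{2.2} \underline{The problem}. For periodic coefficients, $M$ is parametrized by $\partial\Gamma$ through the slope; see Agmon \cite{Ag} and Lin and Pinchover \cite{LP}, and Murata and Tsuchida \cite{MT} for the Martin kernel. The reason is that a translate by a period of a minimal solution solves the same equation, and is therefore a multiple of that solution. This argument is lost in a random medium, and three questions arise.
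\begin{itemize}
\item[a)] Does every minimal solution have a slope?
\item[b)] Which slopes occur, and how many times?
\item[c)] Does the Martin kernel converge when its pole goes to infinity in a given direction?
\end{itemize}
They are the positive temperature form of Newman's questions \cite{Ne} on geodesic rays and Busemann functions in first passage percolation.

\pp{2.3} \underline{Earlier work}. Quenched Lyapunov exponents were constructed by Sznitman \cite{Sz1,Sz2} for Poissonian potentials and by Zerner \cite{Ze} on the lattice. Janjigian, Nurbavliyev and Rassoul-Agha \cite{JNR} gave a variational formula for them in terms of stationary cocycles. Cardaliaguet and Souganidis \cite{CS} constructed correctors of viscous Hamilton--Jacobi equations at extreme points, which is the existence part of b).

The classification results known to us concern other models, and rely on independence or finite energy, or on exact solvability. They include the work of Damron and Hanson \cite{DH} and Ahlberg and Hoffman \cite{AH} on planar first passage percolation, of Janjigian and Rassoul-Agha \cite{JR} on directed polymers, and of Rassoul-Agha and Sweeney \cite{RS} on the directed landscape. We know of no published description of $M$ for Brownian motion in a planar Poissonian potential.

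\pp{2.4} \underline{Results}.

1) Theorem \ref{main} answers a) and b) under (H1)--(H3). Every minimal solution has a slope, the slopes are exactly the extreme points of $\Gamma$, and none occurs more than twice.

2) Theorem \ref{thG} answers c) in the directions where $\Gamma$ is regular, in a sense defined there. For isotropic Poissonian potentials all directions are regular.

3) Theorem \ref{thB} and Corollary \ref{coP} deduce the convergence of Wiener measure weighted by $\exp\{-\int V(X_s)ds\}$ up to the hitting time of a distant disc.

\pp{2.5} \underline{The method}. In the plane, the logarithmic gradients of three minimal solutions form a triangle whose orientation is the same at every point. The signed area of this triangle is a Jacobian, so its spatial mean depends only on the three slopes. Once we have enough solutions to account for the whole area of $\Gamma$, there is no room for others.

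Several tools are borrowed. Section \ref{prel} uses a nodal domain argument of the kind introduced by Cheng \cite{Ch}, and we claim no novelty for that section. Positivity of Jacobians is familiar in planar homogenization \cite{AN}. Stationary solutions are built by the averaging method of \cite{Ho,DH,CS}. Our area identity is a planar analogue of the formula expressing the Lyapunov exponent on the line through the means of the two Weyl functions \cite{JM}. The passage from a ratio limit to a Doob transform in Section \ref{brown} is the penalization argument of Roynette, Vallois and Yor \cite{RVY}.

\pp{2.6} Section \ref{prel} deals with a fixed environment. Section \ref{erg} contains the classification, Section \ref{kernel} treats the Martin kernel, and Section \ref{brown} treats Brownian paths.

\section{Preliminaries}\label{prel}

\pp{3.1} Fix $\varphi\in K$. A function $w$ solves $Lw=0$ if and only if $w/\varphi$ is harmonic for the Doob transform $\frac12\sum a_{ij}\partial_{ij}+(b+a\nabla\log\varphi)\cdot\nabla$, which has no term of order zero. Hence $L$ satisfies the maximum principle on bounded open sets, and the Dirichlet problem is solvable on discs \cite[Chap.~9]{GT}.

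Harnack's inequality and the interior $W^{2,p}$ estimate, applied at scale $1/\Lambda_0(\tau_x\omega)$, give a constant $c=c(\kappa)$ such that
\begin{equation}\label{grad}
|\nabla\log u(x)|\le\Lambda(x):=c\,\Lambda_0(\tau_x\omega)
\end{equation}
for every positive solution $u$ in $D(x,1)$. By the same estimates, $K$ is compact in $C^1_{\rm loc}$. Moreover, positive solutions on discs exhausting the plane, normalized at $0$, have $C^1_{\rm loc}$ limit points in $K$.

If $K$ has more than one element, $L$ is subcritical \cite{Pi}. This means that the Dirichlet Green functions $G_R$ of the discs $D_R$ increase to a Green function $G$. The function $G(\cdot,y)$ is a positive solution off $y$ and tends to $+\infty$ at $y$. We give it the value $+\infty$ there.

\pp{3.2} We need three facts about nodal sets.

\begin{lemma}\label{n1}
Let $u\in M$, $c>0$, and let $v\ge0$ be a solution on $\R^2$. Then $\{cu>v\}$ has at most one component.
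\end{lemma}
\begin{proof}
Suppose that $O_1,O_2$ are distinct components, and put $s_i=(cu-v)1_{O_i}$. Let $v_{i,R}$ solve the Dirichlet problem in $D_R$ with boundary values $s_i$. The maximum principle, in $D_R$ and in $O_i\cap D_R$, gives $s_i\le v_{i,R}\le cu$. So $v_{i,R}$ increases with $R$, and by minimality its limit is $c_iu$ with $c_i>0$.

The functions $s_i\le c_iu$ are positive on disjoint sets, so $s_1+s_2\le\max(c_1,c_2)u$. The same bound then holds for $v_{1,R}+v_{2,R}$. Thus $c_1+c_2\le\max(c_1,c_2)$, which is absurd.
\end{proof}

\begin{lemma}\label{n2}
Let $w=cG(\cdot,y)+z$, where $c>0$ and $z$ is a solution on $\R^2$. Every component of $\{w>0\}$ that does not contain $y$ meets $\{z>0\}$.
\end{lemma}
\begin{proof}
Let $O$ be such a component, so that $y\notin\bar O$, and suppose that $z\le0$ on $O$. For $R>|y|$ we have $w\le c(G-G_R)(\cdot,y)$ on the boundary of $O\cap D_R$, and hence inside. Letting $R\to\infty$ gives $w\le0$ on $O$, a contradiction.
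\end{proof}

\begin{lemma}\label{n3}
Let $w$ be a non-zero solution on $\R^2$, or a function as in Lemma \ref{n2}. If $w(x)=0$ and $\nabla w(x)=0$ at some point $x$, then $\{w>0\}$ has at least two components.
\end{lemma}
\begin{proof}
In local isothermal coordinates $\zeta\in\mathbb C$, centred at a zero of $w$, we have $|\Delta w|\le C(|w|+|\nabla w|)$. The Hartman--Wintner theorem (\cite{HW}, \cite[Chap.~7]{Sc}) states that either $w$ vanishes near that point, or $w=\mathrm{Re}(\beta\zeta^n)+o(|\zeta|^n)$ with $\beta\ne0$ and $n\ge1$. By connectedness, the first alternative would force $w\equiv0$. At $x$ we have $n\ge2$. So four arcs issue from $x$ on which $w$ has, in cyclic order, the signs $+,-,+,-$.

If $\{w>0\}$ were connected, initial pieces of the two positive arcs could be completed to a Jordan curve in $\{w>0\}\cup\{x\}$. The two negative arcs lie on opposite sides of this curve. So $\{w<0\}$ would have a bounded component, in which $w$ is a solution vanishing on the boundary. This contradicts the maximum principle.
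\end{proof}

\pp{3.3} Put $\Phi_x(u)=\nabla\log u(x)$ and $C(x)=\Phi_x(K)$. The set $C(x)$ is compact and convex, being a linear image of the set of positive solutions normalized at $x$. We write $|\cdot|$ for area, $p\times p'=\det(p,p')$, and
$$[p_1,p_2,p_3]=(p_2-p_1)\times(p_3-p_1),\qquad J(u_1,u_2,u_3)(x)=[\Phi_xu_1,\Phi_xu_2,\Phi_xu_3].$$
A \emph{side} of a planar convex set is a maximal non-trivial segment in its boundary.

\begin{prop}\label{order}
The set $M$ is compact, and for each $x$ the map $\Phi_x$ is a homeomorphism from $M$ onto $\ext C(x)$. For distinct $u_1,u_2,u_3\in M$, the function $J(u_1,u_2,u_3)$ never vanishes, and so has constant sign.
\end{prop}
\begin{proof}
Normalize solutions at $x$, so that $\Phi_x$ is affine. Suppose that $u$ is minimal, $v$ is positive and $\Phi_xu=\Phi_xv$. Lemmas \ref{n1} and \ref{n3}, applied to $u-v$, show that $u=v$. If $\Phi_xu$ is the midpoint of $\Phi_xv_1$ and $\Phi_xv_2$, it follows that $u=(v_1+v_2)/2$, whence $v_1=v_2=u$. So $\Phi_xu$ is extreme.

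Conversely, the preimage of an extreme point is a closed face, and hence contains a minimal solution. Thus $M=\Phi_x^{-1}(\ext C(x))$, and $\Phi_x$ is injective on this set. Finally, the extreme points of a planar compact convex set form a closed set, and no three of them are collinear.
\end{proof}

The counterclockwise order on $\partial C(x)$ therefore defines a cyclic order on $M$ which does not depend on $x$. The \emph{arc} $(u,v)=\{w\in M:J(u,w,v)>0\}$ is open in $M$. If $M$ has at least three elements and $u\ne v$, this arc is empty exactly when the boundary of $C(0)$ runs from $\Phi_0u$ to $\Phi_0v$ along a side.

The sets $K(\omega)$ and $M(\omega)$ are compact and have measurable graphs, since the equation can be tested against countably many functions. After completing the $\sigma$-field, we may therefore take maxima over them and make measurable selections \cite[Chap.~III]{CV}.

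\section{The stationary ergodic case}\label{erg}

\begin{theorem}\label{main}
Assume (H1)--(H3).
\begin{enumerate}
\item Almost surely, there is a continuous map $\sigma$ from $M$ onto $\ext\Gamma$ such that
\begin{equation}\label{unif}
\lim_{|x|\to\infty}\ \frac1{|x|}\,\sup_{u\in M}\big|\log u(x)-\sigma(u)\cdot x\big|=0 .
\end{equation}
\item Almost surely, every $h\in\ext\Gamma$ has one or two preimages, and at most countably many have two.
\item If $\Gamma$ is not a point, each fixed $h\in\ext\Gamma$ has almost surely exactly one preimage.
\item $\E|C(0)|=|\Gamma|$.
\end{enumerate}
\end{theorem}

\begin{coro}\label{all}
Almost surely, every positive solution $v$ can be written $v=\int_Mu\,\nu(du)$, and then
$$\log v(x)=\max_{u\in\operatorname{supp}\nu}\sigma(u)\cdot x+o(|x|).$$
In particular, the positive solutions of slope $h$ are the positive combinations of the elements of $\sigma^{-1}(h)$, and there are none if $h\notin\ext\Gamma$.
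\end{coro}

Two examples illustrate the statement.

\begin{exam}
For $L=\frac12\Delta-\lambda$ with $\lambda>0$, the minimal solutions are $e^{h\cdot x}$ with $|h|^2=2\lambda$. Here $C(x)=\Gamma$ is a disc.
\end{exam}

\begin{exam}
The set $\ext\Gamma$ cannot be replaced by $\partial\Gamma$. Take $L=\frac12\Delta-\lambda-W(x_2)$ with $\lambda>0$. Let $W\ge0$ be bounded, stationary, ergodic and non-zero, and vanish on arbitrarily long intervals. By (\ref{grad}), a minimal solution is proportional to its translates in $x_1$. So it equals $e^{sx_1}\psi(x_2)$ with $\psi''=(2\lambda-s^2+2W)\psi$, and positivity forces $s^2\le2\lambda$. For $s=\sqrt{2\lambda}$ there are an increasing and a decreasing positive solution $\psi$. Their logarithmic derivatives are stationary, with means of opposite signs. Hence $\Gamma$ has a side on the line $h_1=\sqrt{2\lambda}$.
\end{exam}

We prepare the proof with Lemmas \ref{blow}--\ref{exist}. We shall use the ergodic theorem in the following form: if $Z$ is integrable, then almost surely
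\begin{equation}\label{ET}
\int\chi(x)\,Z\circ\tau_{Rx}\,dx\ \longrightarrow\ \E Z\int\chi\qquad(R\to\infty)
\end{equation}
for all continuous compactly supported $\chi$. For a non-ergodic action, $\E Z$ is replaced by the conditional expectation given the invariant $\sigma$-field. We shall also use the identity
\begin{equation}\label{null}
\int\chi\,\nabla f\times\nabla g=-\int f\,\nabla\chi\times\nabla g,\qquad f,g\in W^{1,2}(D),\ \chi\in C_c^\infty(D).
\end{equation}
For $u\in K$ put $u^{[R]}(x)=R^{-1}\log u(Rx)$. Then $u$ has slope $h$ exactly when $u^{[R]}(x)\to h\cdot x$ uniformly on $D$.

\begin{lemma}\label{blow}
The following hold almost surely.
\begin{enumerate}
\item If $R_n\to\infty$ and $u_n\in K$, a subsequence of $u_n^{[R_n]}$ converges uniformly on $D$ and weakly in $W^{1,q}(D)$. The limit $g$ satisfies $g(0)=0$ and $\nabla g\in\Gamma$ a.e.
\item If $u_{i,n}^{[R_n]}\to g_i$ in this sense for $i=1,2,3$, then $J(u_{1,n},u_{2,n},u_{3,n})(R_n\,\cdot)$ converges to $[\nabla g_1,\nabla g_2,\nabla g_3]$ in the sense of distributions.
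\end{enumerate}
In particular, if $u_1,u_2,u_3$ have slopes $h_1,h_2,h_3$, then for $\chi\in C_c^\infty(D)$,
\begin{equation}\label{meanJ}
\int\chi(x)\,J(u_1,u_2,u_3)(Rx)\,dx\ \longrightarrow\ [h_1,h_2,h_3]\int\chi .
\end{equation}
\end{lemma}
\begin{proof}
By (\ref{ET}), $\int_D\Lambda(Rx)^qdx$ stays bounded as $R\to\infty$. Compactness then follows from (\ref{grad}) and Morrey's embedding, because $q>2$.

Let $\xi\in\mathbb Q^2$, $T\in\mathbb N$ and $0\le\chi\in C_c^\infty(D)$. Then
$$\int R_n\big(\chi(x-T\xi/R_n)-\chi(x)\big)u_n^{[R_n]}(x)\,dx\le\int\chi(x)\,F(R_nx,R_nx+T\xi)\,dx .$$
In the limit, $T\int\chi\,\xi\cdot\nabla g\le\E F(0,T\xi)\int\chi$. Letting $T\to\infty$ gives $\xi\cdot\nabla g\le\alpha(\xi)$ a.e., which proves point 1. Point 2 follows from (\ref{null}), whose right-hand side pairs a uniformly convergent factor with a weakly convergent one.
\end{proof}

By (\ref{meanJ}) and Proposition \ref{order}, \emph{minimal solutions whose slopes are distinct extreme points of $\Gamma$ are in the same cyclic order as their slopes}.

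\begin{lemma}\label{area}
$\E|C(0)|\le|\Gamma|$.
\end{lemma}
\begin{proof}
Note that $|C(0)|\le\pi\Lambda(0)^2$ is integrable. Fix a typical $\omega$, a number $\eps>0$, and $0\le\chi\in C_c^\infty(D)$ with $\int\chi=1$. By (\ref{ET}), $\int\chi(x)|C(Rx)|dx\to\E|C(0)|$. We may suppose that $M$ has at least three elements, since otherwise $|C(\cdot)|\equiv0$.

For a cyclic sequence $p=(p_i)$ in $\R^2$, let $A(p)=\frac12\sum_ip_i\times p_{i+1}$. This is the area of the polygon $p$ when that polygon is convex and counterclockwise. Polarization gives
\begin{equation}\label{polar}
A(p)-A(p')=\frac14\sum_i(p_i-p_i')\times(s_{i+1}-s_{i-1}),\qquad s=p+p'.
\end{equation}

a) Fix $R$. By Proposition \ref{order} and monotone convergence, we can choose $u_1,\dots,u_m\in M$, in cyclic order, so that the functions $f_i=u_i^{[R]}$ satisfy
$$\int\chi(x)|C(Rx)|\,dx\le\int\chi\,A(\nabla f)+\frac1R .$$
We have no control on $m$, so we thin out this family. Let $i_1=1$, and let $i_{k+1}$ be the first $i>i_k$ with $\|f_i-f_{i_k}\|_{L^\infty(D)}>\eps$. This stops at some index $i_N$; put $i_{N+1}=m+1$. Define $f_i'=f_{i_k}$ for $i_k\le i<i_{k+1}$, so that $|f_i-f_i'|\le\eps$ on $D$.

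At each $x$, the polygons $\nabla f(x)$ and $\nabla f'(x)$ are convex and lie in a disc of radius $\Lambda(Rx)$. Their perimeters are therefore at most $2\pi\Lambda(Rx)$. Combining (\ref{polar}) with (\ref{null}), we get
\begin{equation}\label{thin}
\Big|\int\chi\,\big(A(\nabla f)-A(\nabla f')\big)\Big|\le2\pi\eps\int|\nabla\chi(x)|\,\Lambda(Rx)\,dx .
\end{equation}
All the $f_i$ vanish at $0$, so Morrey's inequality also gives
$$(N-1)\eps^q\le c\sum_{k<N}\int_D|\nabla f_{i_{k+1}}-\nabla f_{i_k}|^q\le c\int_D\big(2\pi\Lambda(Rx)\big)^qdx .$$
Hence $N$ stays bounded as $R\to\infty$.

b) Take a sequence $R\to\infty$ along which $N$ is constant and each $f_{i_k}$ converges to some $g_k$ as in Lemma \ref{blow}. Put $p_k=\nabla g_k$. Almost everywhere, $p_k\in\Gamma$ and $[p_1,p_k,p_l]\ge0$ for $1<k<l$. Moreover,
$$\int\chi\,A(\nabla f')\ \longrightarrow\ \int\chi\ \frac12\sum_{k=2}^{N-1}[p_1,p_k,p_{k+1}].$$
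For $k<l$, two non-degenerate triangles $p_1p_kp_{k+1}$ and $p_1p_lp_{l+1}$ lie on opposite sides of the line through $p_1$ and $p_{k+1}$. These triangles thus have disjoint interiors. They lie in $\Gamma$, so the limit is at most $|\Gamma|$.

With (\ref{thin}) we obtain $\E|C(0)|\le|\Gamma|+2\pi\eps\,\E\Lambda(0)\int|\nabla\chi|$. It remains to let $\eps\to0$.
\end{proof}

Let $\mathcal X=\{f\in C^1(\R^2):f(0)=0\}$. Translations act on $\Omega\times\mathcal X$ by
$$\theta_z(\omega,f)=\big(\tau_z\omega,\ f(z+\cdot)-f(z)\big),$$
and in the same way when there are several functions $f$.

\begin{lemma}\label{exist}
Let $S\subset\ext\Gamma$ be countable. There is a $\theta$-invariant probability $Q$ on $\Omega\times\mathcal X^S$, with first marginal $\PP$, such that $Q$-a.s., for each $h\in S$, the function $u_h=e^{f_h}$ belongs to $M(\omega)$ and has slope $h$.
\end{lemma}
\begin{proof}
a) Let $\mathcal Q$ be the set of probabilities on $\Omega\times\mathcal X$ that have first marginal $\PP$ and are carried by $\{e^f\in M(\omega)\}$. We test them against bounded functions that are measurable in $\omega$ and continuous in $f$. Since $M(\omega)$ is compact, $\mathcal Q$ is sequentially compact by Prohorov's theorem for random measures \cite[Chap.~4]{Cr}. Each $\theta_z$ acts continuously on $\mathcal Q$. The mean $m(Q)=E_Q[\nabla f(0)]$ is continuous by (\ref{grad}).

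Suppose that $Q\in\mathcal Q$ is invariant, and let $H$ be the conditional expectation of $\nabla f(0)$ given the invariant $\sigma$-field. By (\ref{ET}) and Lemma \ref{blow}, $e^f$ has slope $H$ and $H\in\Gamma$, $Q$-a.s. Hence $m(Q)\in\Gamma$. If $m(Q)$ is extreme, then $H=m(Q)$ a.s.

b) The means of invariant elements of $\mathcal Q$ form a compact convex subset of $\Gamma$. We show that this subset is all of $\Gamma$.

Fix $\xi$. The maximum in (\ref{defF}) is attained on $M$, so we can select $f_n(\omega)$ with $e^{f_n}\in M$ and $f_n(n\xi)=F(0,n\xi)$. Let $T$ be uniform on $[0,n]$ and $Y$ uniform on $D_{\sqrt n}$, independent of each other and of $\omega$. The law $Q_n$ of $\theta_{T\xi+Y}(\omega,f_n)$ belongs to $\mathcal Q$, and
$$m(Q_n)\cdot\xi=\frac1n\,\E\big[f_n(Y+n\xi)-f_n(Y)\big]\ge\frac1n\Big(\E F(0,n\xi)-2\sqrt n\,\E\Lambda(0)\Big).$$
For each $z$, $\theta_zQ_n-Q_n$ tends to $0$ in total variation. So any limit point $Q$ is invariant and satisfies $m(Q)\cdot\xi\ge\alpha(\xi)$. This proves the claim.

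c) For $h\in S$, choose an invariant $Q^h=\PP(d\omega)Q^h_\omega(df)$ with mean $h$. Then $Q=\PP(d\omega)\bigotimes_hQ^h_\omega(df_h)$ has the required properties.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{main}]
Suppose first that $|\Gamma|=0$. By Lemma \ref{area}, $C(0)$ is a.s.\ a point or a segment, so $M$ has at most two elements. If $\Gamma$ is a non-trivial segment, Lemma \ref{exist} provides one element for each endpoint. If $\Gamma=\{h\}$, every element of $K$ has slope $h$ by Lemma \ref{blow}. The theorem follows in both cases.

Suppose now that $|\Gamma|>0$. Let $S$ be a countable dense subset of $\ext\Gamma$ that contains the endpoints of all sides of $\Gamma$. We work under the measure $Q$ of Lemma \ref{exist}. Conclusions that involve only $\omega$ then hold $\PP$-a.s.

\smallskip
a) \emph{The $u_h$, $h\in S$, are dense in $M$.} They are in the same cyclic order as their slopes. So, for finite $S'\subset S$, the area of $\conv\{\Phi_xu_h:h\in S'\}$ is a fixed sum of terms $\frac12J(x)$. By (\ref{meanJ}) and (\ref{ET}), its expectation is $|\conv S'|$.

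Let $S'$ increase to $S$, and let $C'\subset C(0)$ be the closed convex hull of all the $\Phi_0u_h$. We obtain $E_Q|C'|=|\Gamma|$. With Lemma \ref{area}, this proves point 4 and shows that $|C'|=|C(0)|$ a.s. These convex sets have non-empty interior, so they are equal. The extreme points of $C'$ lie in the closure of $\{\Phi_0u_h:h\in S\}$, and Proposition \ref{order} gives the density.

\smallskip
b) \emph{Every minimal solution has a slope.} Given $\eps>0$, choose $h_1,\dots,h_N\in S$ in cyclic order, with $N\ge3$, so that each arc of $\partial\Gamma$ from $h_i$ to $h_{i+1}$ is a side or has length at most $\eps$. To do so, subdivide $\partial\Gamma$ with mesh less than $\eps/3$. Replace each subdivision point that is extreme by a point of $S$ within arc length $\eps/3$, and replace each other one by the two endpoints of its side.

If the arc from $h_i$ to $h_{i+1}$ is a side, the open arc $(u_{h_i},u_{h_{i+1}})$ contains no $u_h$, and it is empty by a). Otherwise, let $v_n\in(u_{h_i},u_{h_{i+1}})$ and $R_n\to\infty$, and let $g$ be a limit point of $v_n^{[R_n]}$. Lemma \ref{blow} gives $\nabla g\in\Gamma$ and $[h_i,\nabla g,h_{i+1}]\ge0$ a.e. So $\nabla g$ lies in the convex hull of the arc from $h_i$ to $h_{i+1}$, and $|\nabla g-h_i|\le\eps$.

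Define $i(u)=i$ when $u=u_{h_i}$ or $u\in(u_{h_i},u_{h_{i+1}})$. We have shown that
$$\limsup_{R\to\infty}\ \sup_{u\in M}\ \sup_{x\in D}\big|u^{[R]}(x)-h_{i(u)}\cdot x\big|\le\eps .$$
As $\eps$ is arbitrary, $u^{[R]}(x)$ converges uniformly on $M\times D$ to a linear function $\sigma(u)\cdot x$. This is (\ref{unif}), and it shows that $\sigma$ is continuous. Since $\sigma(u_h)=h$, step a) gives $\sigma(M)=\bar S=\ext\Gamma$. Point 1 is proved.

\smallskip
c) \emph{The fibres are finite.} Let $h\in\ext\Gamma$. For distinct $k,k'\in S\setminus\{h\}$, the sign of $J(u,u_k,u_{k'})$ is the same for all $u\in\sigma^{-1}(h)$. So the pair $u_k,u_{k'}$ does not separate two points of this fibre. Consequently, if we cut $M$ at finitely many points of the fibre, all the $u_k$ with $k\ne h$ lie in one of the resulting open arcs.

Cut at three points of the fibre. One of them is not in the closure of that arc, and by a) it must be $u_h$, with $h\in S$. So the fibre has at most two points if $h\notin S$, and at most three if $h\in S$.

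If $h\notin S$ and the fibre is $\{u,v\}$, one of the arcs $(u,v)$, $(v,u)$ contains no $u_k$ and is therefore empty. Hence
\begin{equation}\label{side}
\Phi_0u\text{ and }\Phi_0v\text{ are the endpoints of a side of }C(0).
\end{equation}
Since $C(0)$ has at most countably many sides, there are at most countably many such $h$.

\smallskip
d) \emph{The fibres over $S$ are singletons.} Fix distinct $h,k\in S$, and put
$$Z=\max\big\{|J(u,v,w)(0)|:\ u,v\in\sigma^{-1}(h),\ w\in\sigma^{-1}(k)\big\}\le4\Lambda(0)^2 .$$
Translations preserve slopes, so $Z\circ\tau_x$ is the same maximum with $0$ replaced by $x$. By c) there are finitely many triples. For each of them $J$ has constant sign, and has spatial mean $[h,h,k]=0$ by (\ref{meanJ}). Hence $\E Z=0$ by (\ref{ET}), and Proposition \ref{order} shows that $\sigma^{-1}(h)$ is a singleton.

Together with c), this proves point 2. It also proves point 3, because $S$ may be chosen to contain any given extreme point.
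\end{proof}

\begin{proof}[\bf Proof of Corollary \ref{all}]
Since $M$ is compact, the representation follows from the Krein--Milman theorem. By (\ref{unif}), $v(x)=e^{o(|x|)}\int e^{\sigma(u)\cdot x}\nu(du)$, which gives the upper bound. For the lower bound, cover $\operatorname{supp}\nu$ by finitely many open sets of positive measure on which $\sigma$ varies by at most $\eps$. The last assertion holds because the support function of a compact set is linear only when the set is a point.
\end{proof}

\section{The Martin kernel}\label{kernel}

Assume that $|\Gamma|>0$. Then $M$ has at least three elements, so $G$ exists. We call a unit vector $\xi$ \emph{regular} if $h\mapsto h\cdot\xi$ has a unique maximizer $h(\xi)$ on $\Gamma$, and $h(\xi)$ is not an endpoint of a side of $\Gamma$. If $\Gamma$ is strictly convex, every $\xi$ is regular.

\begin{theorem}\label{thG}
Almost surely, the following hold for every sequence $y_n\to\infty$ such that $G(\cdot,y_n)/G(0,y_n)$ converges to some $k\in K$.
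\begin{enumerate}
\item Either $k$ is minimal, or it is a convex combination of two minimal solutions whose slopes are equal or are the endpoints of a side of $\Gamma$.
\item If $y_n/|y_n|\to\xi$ and $\xi$ is regular, then $k\in\conv\sigma^{-1}(h(\xi))$.
\end{enumerate}
In particular, if $\xi$ is regular and $\sigma^{-1}(h(\xi))=\{u\}$, then $G(x,y)/G(0,y)\to u(x)$ as $|y|\to\infty$ and $y/|y|\to\xi$.
\end{theorem}

\begin{proof}
Write $k_n=G(\cdot,y_n)/G(0,y_n)$, $\Phi=\Phi_0$ and $p_n=\nabla k_n(0)$, so that $p_n\to\Phi k$. Since $\Phi$ is affine on $K$, we have the following observation: if $\Phi k$ lies in a face of $C(0)$, then any measure on $M$ representing $k$ is carried by the preimage of that face.

a) Suppose that $p_n=\Phi v$ for some $v\in K$. Then $k_n-v$ vanishes at $0$ together with its gradient, while $\{k_n>v\}$ is connected by Lemma \ref{n2}. This contradicts Lemma \ref{n3}. So $p_n\notin C(0)$, and therefore $\Phi k\in\partial C(0)$.

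By the observation, $k$ is minimal or is a combination of two minimal solutions $u,v$ with $(u,v)$ empty. Suppose that $\sigma(u)\ne\sigma(v)$. No extreme point of $\Gamma$ lies strictly between them, since its preimage would belong to $(u,v)$. This proves point 1.

b) Let $h=h(\xi)$, and let $h_1,h,h_2$ be distinct extreme points of $\Gamma$ in counterclockwise order. Choose $u_1,v,u_2\in M$ with these slopes. We claim that
\begin{equation}\label{cap}
\Phi k\in\conv\Phi\big(\{u_1,u_2\}\cup(u_1,u_2)\big).
\end{equation}
The right-hand side is the part of $C(0)$ that lies on the same side as $\Phi v$ of the line through $\Phi u_1$ and $\Phi u_2$.

If (\ref{cap}) fails, the segment from $\Phi k$ to $\Phi v$ crosses this line. The crossing point belongs to $C(0)$ and is not extreme, so it lies strictly between $\Phi u_1$ and $\Phi u_2$. For large $n$ we can therefore write
$$(1-t_n)p_n+t_n\Phi v=s_n\Phi u_1+(1-s_n)\Phi u_2,\qquad s_n\in(0,1),\quad t_n\to t\in(0,1).$$
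Put $z=t_nv-s_nu_1-(1-s_n)u_2$ and $w=(1-t_n)k_n+z$. Then $w(0)=0$ and $\nabla w(0)=0$. By Lemma \ref{n3}, $\{w>0\}$ has a component $O$ that does not contain $y_n$. By Lemma \ref{n2}, $O$ meets $\{z>0\}$. The latter set is connected by Lemma \ref{n1} and is contained in $\{w>0\}$, so it is contained in $O$. Thus $z(y_n)\le0$, and
$$t_nv(y_n)\le\max\big(u_1(y_n),u_2(y_n)\big).$$
Take logarithms, divide by $|y_n|$ and let $n\to\infty$. We get $h\cdot\xi\le\max(h_1\cdot\xi,h_2\cdot\xi)$, which contradicts the uniqueness of the maximizer. This proves (\ref{cap}).

c) Since $h$ is not an endpoint of a side, we can let $h_1$ and $h_2$ tend to $h$ from either side. The slopes of the elements of $(u_1,u_2)$ lie between $h_1$ and $h_2$. By compactness of $M$ and continuity of $\sigma$, (\ref{cap}) yields $\Phi k\in\conv\Phi(\sigma^{-1}(h))$. This set is an extreme point of $C(0)$ or, by (\ref{side}), a side. The observation now gives point 2.
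\end{proof}

\section{The Brownian case}\label{brown}

Take $L=\frac12\Delta-V$, where $V\ge0$ satisfies (H2). Let $(X_t)$ be planar Brownian motion under $P_x$, with filtration $(\mathcal F_t)$, and let $H_y$ be its entrance time in $\overline{D(y,1)}$. Define
$$e(x,y)=E_x\Big[\exp\Big\{-\int_0^{H_y}V(X_s)ds\Big\}\Big],\qquad
P^{y}=\frac1{e(0,y)}\exp\Big\{-\int_0^{H_y}V(X_s)ds\Big\}\,P_0 .$$
Thus $P^y$ is the law of the motion conditioned to reach the disc before it is killed at rate $V$.

\begin{theorem}\label{thB}
\begin{enumerate}
\item For every $\xi$, $\alpha(\xi)=\lim_{t\to\infty}-t^{-1}\E\log e(0,t\xi)$.
\item Suppose that $|\Gamma|>0$. Almost surely, the following holds for every regular $\xi$ such that $\sigma^{-1}(h(\xi))$ is a singleton $\{u\}$. As $|y|\to\infty$ and $y/|y|\to\xi$, the measure $P^y$ converges in total variation on each $\mathcal F_t$ to the law of the diffusion
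\begin{equation}\label{sde}
X_t=B_t+\int_0^t\nabla\log u(X_s)\,ds ,
\end{equation}
where $B$ is a Brownian motion. This diffusion is transient, and every limit point of $X_t/|X_t|$ is an outer normal to $\Gamma$ at $h(\xi)$.
\end{enumerate}
\end{theorem}

\begin{proof}
a) Let $\xi\ne0$ and $\ell(t)=-\E\log e(0,t\xi)$. The function $e(\cdot,y)$ is a positive solution outside $\overline{D(y,1)}$. On $D(y,3)$ it is at least $c\exp\{-\|V\|_{L^\infty(D(y,4))}\}$. With (\ref{grad}) and (H2), this shows that $\ell$ is locally bounded.

For $v\in K$, optional stopping gives $1\ge e(0,y)\inf_{D(y,1)}v$. Hence $F(0,y)\le-\log e(0,y)+\sup_{D(y,1)}\Lambda$, and $\liminf\ell(t)/t\ge\alpha(\xi)$.

Conversely, fix $T>0$ and put $y=(t+T)\xi$. By stationarity,
$$\ell(t+T)-\ell(t)=\E\log\frac{e(T\xi,y)}{e(0,y)} .$$
For large $t$, the integrand is bounded by the integral of $\Lambda$ along $[0,T\xi]$. Its upper limit is at most $F(0,T\xi)$, because the limit points of $e(\cdot,y)/e(0,y)$ belong to $K$. Fatou's lemma and summation give $\limsup\ell(t)/t\le\E F(0,T\xi)/T$. Letting $T\to\infty$ proves point 1.

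b) The function $e(\cdot,y)$ is the Green potential of the equilibrium measure of $\overline{D(y,1)}$ \cite[Chap.~2]{Sz2}. So $e(x,y)/e(0,y)$ is an average of the ratios $G(x,z)/G(0,z)$ over $|z-y|\le1$, and it tends to $u(x)$ by Theorem \ref{thG}. By the Markov property, the density of $P^y$ on $\mathcal F_t$ is equal, on $\{H_y>t\}$, to
$$\exp\Big\{-\int_0^tV(X_s)ds\Big\}\frac{e(X_t,y)}{e(0,y)} .$$
It therefore converges $P_0$-a.s.\ to $Z_t=u(X_t)\exp\{-\int_0^tV(X_s)ds\}$.

By (H2) and the Borel--Cantelli lemma, $\Lambda(x)=O(1+|x|)$ almost surely. So the drift in (\ref{sde}) has at most linear growth, and the diffusion does not explode. By It\^o's formula and Girsanov's theorem, $Z_t$ is the density of its law on $\mathcal F_t$, and $E_0Z_t=1$. Scheff\'e's lemma gives the convergence.

c) Let $v\in M\setminus\{u\}$. For the diffusion (\ref{sde}), $(v/u)(X_t)$ is a positive supermartingale, so it converges. As $v/u$ is not constant, the diffusion is not recurrent, and $|X_t|\to\infty$. Since $(v/u)(X_t)$ is bounded along each path, every limit point $\zeta$ of $X_t/|X_t|$ satisfies $(\sigma(v)-h(\xi))\cdot\zeta\le0$. We conclude by letting $v$ run through a countable dense subset of $M$.
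\end{proof}

We end with the Poissonian potential $V(x)=\lambda+\sum_iW(x-x_i)$. Here $\lambda\ge0$, $(x_i)$ is a homogeneous Poisson process, and $W\ge0$ is bounded, measurable, compactly supported and not a.e.\ zero. Hypothesis (H2) holds for every $q$. Sznitman (\cite{Sz1}, \cite[Chap.~5]{Sz2}) proved that $-t^{-1}\log e(0,t\xi)$ converges a.s.\ and in $L^1$ to a norm of $\xi$. By Theorem \ref{thB} this norm is $\alpha$, so $\Gamma$ is its dual unit ball. If $W$ is radial, then $\alpha(\xi)=\rho|\xi|$ with $\rho>0$, and the preceding theorems take the following form.

\begin{coro}\label{coP}
For a Poissonian potential with radial $W$, we have $\E|C(0)|=\pi\rho^2$. There is a random set $\mathcal E$ of unit vectors, a.s.\ at most countable and with $\PP(\xi\in\mathcal E)=0$ for each $\xi$, such that almost surely:
\begin{enumerate}
\item The minimal positive solutions of $\frac12\Delta u=Vu$ with $u(0)=1$ consist of one solution $u_\xi$ of slope $\rho\xi$ for each unit vector $\xi\notin\mathcal E$, and two solutions of slope $\rho\xi$ for each $\xi\in\mathcal E$.
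\item For every $\xi\notin\mathcal E$, as $y\to\infty$ in the direction $\xi$, the law $P^y$ converges to that of the diffusion with drift $\nabla\log u_\xi$. For this diffusion, $X_t/|X_t|\to\xi$.
\end{enumerate}
\end{coro}

\end{document}
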